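\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{ithm}{Theorem}
\renewcommand{\theithm}{\Alph{ithm}}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\Un}{U}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\BS}{BS}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vb}{vb}

\begin{document}
\title{Frobenius stability, largeness and property $(\tau)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study finitely generated groups which are stable in the Frobenius norm, or in an unnormalised Schatten $p$-norm with $1\le p<\infty$. We prove that such a group has property~$(\tau)$ if its virtual first Betti number is zero, has a relative form of~$(\tau)$ if this number is one, and is large otherwise. We deduce that a finitely generated amenable group which is residually finite or virtually solvable is stable if and only if it is virtually cyclic. This was previously known for nilpotent groups when $p>1$. We also show that no lattice in $\PSL_2(\C)$ is stable, and that stable K\"ahler groups have property~$(\tau)$.
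\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
The problem of correcting an approximate unitary representation of a group to a true one goes back at least to~\cite{Kaz82,Voi83}. Its version for the Frobenius norm came to prominence in~\cite{DGLT20}, where it led to the first groups which cannot be approximated by unitary matrices in that norm. A good deal is now known about how to prove that a group is Frobenius stable, but much less about what stability implies for the group. In particular, while stability of amenable groups has been characterised for the normalised Hilbert--Schmidt norm~\cite{HS18} and for permutations~\cite{BLT19}, the Frobenius case has remained open even for solvable groups. We describe earlier work in Section~\ref{subsec: history}, after stating our results.

Fix $1\le p<\infty$, and let $\|T\|_p=(\tr|T|^p)^{1/p}$. An \emph{asymptotic representation} of a group~$\Gamma$ is a sequence of maps $\varphi_n:\Gamma\to\Un(d_n)$ such that
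\[\|\varphi_n(gh)-\varphi_n(g)\varphi_n(h)\|_p\to0\qquad(g,h\in\Gamma).\]
The group is \emph{$p$-stable} if for each such sequence there are homomorphisms $\rho_n:\Gamma\to\Un(d_n)$ with $\|\varphi_n(g)-\rho_n(g)\|_p\to0$ for all~$g$. Frobenius stability is the case $p=2$.

Our first result applies to all finitely generated stable groups. Write $\vb_1(\Gamma)$ for the supremum of the first Betti numbers of the finite index subgroups of~$\Gamma$. Recall that $\Gamma$ is \emph{large} if some finite index subgroup surjects onto a non-abelian free group. It has \emph{property~$(\tau)$} if its unitary representations with finite image and no invariant vectors have a uniform spectral gap, that is, if its finite quotients are expanders.

\begin{ithm}[Thms.\ \ref{thm: gap} and \ref{thm: large}]\label{ithm: trichotomy}
Let $\Gamma$ be a finitely generated $p$-stable group.
\begin{enumerate}
\item If $\vb_1(\Gamma)=0$, then $\Gamma$ has property~$(\tau)$.
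\item If $\vb_1(\Gamma)=1$, then there is a normal subgroup~$N$ with $\Gamma/N$ virtually cyclic, such that the unitary representations of~$\Gamma$ with finite image and no $N$-invariant vectors have a uniform spectral gap.
\item If $\vb_1(\Gamma)\ge2$, then $\Gamma$ is large.
\end{enumerate}
\end{ithm}

All three cases occur (Remark~\ref{rem: sharpness}), and none of them leaves much room for an amenable group. Let $N_p(\Gamma)$ be the normal subgroup of those $g\in\Gamma$ such that $\|\varphi_n(g)-1\|_p\to0$ for every asymptotic representation. It is trivial when $\Gamma$ is residually finite.

\begin{ithm}[Thm.\ \ref{thm: amenable} and Cor.\ \ref{cor: solvable}]\label{ithm: amenable}
A finitely generated amenable group~$\Gamma$ is $p$-stable if and only if $\Gamma/N_p(\Gamma)$ is virtually cyclic. If in addition $\Gamma$ is residually finite or virtually solvable, then it is $p$-stable if and only if it is virtually cyclic.
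\end{ithm}

As far as we know, this is new already for $p=2$ and the Baumslag--Solitar groups $\BS(1,n)$ with $|n|\ge2$, the lamplighter group, the lattices in $\mathrm{Sol}$, and Grigorchuk's group. (We do not compute $N_p(\Gamma)$ for a general amenable group, which is the separate problem of approximation.)

The proof of Theorem~\ref{ithm: trichotomy}(3) gives an exact formula for the Betti numbers of cyclic covers. This formula also rules out many large groups.

\begin{ithm}[Cors.\ \ref{cor: Kleinian} and \ref{cor: Kahler}]
No lattice in $\PSL_2(\C)$ is $p$-stable. If the fundamental group of a compact K\"ahler manifold is $p$-stable, then it has property~$(\tau)$.
\end{ithm}

\subsection{A short history}\label{subsec: history}
De Chiffre, Glebsky, Lubotzky and Thom~\cite[Thm.\ 1.2]{DGLT20} proved that a finitely presented group is Frobenius stable if its second cohomology vanishes for all unitary coefficients. They applied this to lattices in $p$-adic groups of higher rank. The method was carried over to other Schatten norms in~\cite{LO20}, and to many lattices in real groups in~\cite{BLSW23}. A group can also be stable because it has no nontrivial approximable quotients; see~\cite{FF25}.

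In the opposite direction, it was shown in~\cite[\S2]{DGLT20} that $\Z^2$ and $\BS(2,3)$ are not Frobenius stable. The results closest to ours are due to Glebe. For $p>1$, he proved that a finitely generated nilpotent group is $p$-stable only if it is virtually cyclic~\cite{Gle22}. He also proved that a non-torsion cup product of two classes in $H^1(\Gamma,\Z)$ obstructs $p$-stability~\cite{Gle23}. These arguments build projective representations out of integral cohomology classes. When $\vb_1(\Gamma)\le1$, as in the examples listed after Theorem~\ref{ithm: amenable}, there are no such cup products in any finite index subgroup.

Alternatives between property~$(\tau)$ and virtual splittings were found in a different setting by Lackenby~\cite{Lac05}. The passage from homology growth in cyclic covers to largeness is due to Howie~\cite{How98}, following Baumslag and Pride~\cite{BP78}. We include the short argument in the form that we need.

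\subsection{Outline of the proofs}
We work with the deformation theory of true representations. As in~\cite{Wei64}, the cocycles $Z^1(\Gamma,\End V)$ are the solutions of the linearised relations of~$\Gamma$ at a representation~$V$. We first show that stability forces an approximate solution of these linear equations to be near an exact one, with a constant independent of~$V$. To do so we spread a small perturbation over many copies of~$V$, correct it using stability, and average the correction over the copies. The nonlinear terms disappear in the limit, provided that we first discard the few directions in which the correction is large.

One consequence is that the dimension of the space of cocycles cannot jump in a family of unitary representations. It can therefore be computed at any convenient point of a connected component. Applied to a circle of characters, this gives the Betti number formula, and hence largeness.

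For the spectral gap, suppose that $f\in V$ is a unit eigenvector of the Laplacian with small eigenvalue $\lambda>0$. The usual way of producing cohomology from such vectors is to rescale the coboundary $g\mapsto gf-f$ and pass to a limit~\cite{Sha00}, but this loses all control of the representation. We use instead the operator-valued Wronskian
\[\omega(g)=(gf)f^*-f(gf)^*\in\End V.\]
It has size about $\sqrt\lambda$, it satisfies the cocycle identity up to an error of size~$\lambda$, and it is exactly orthogonal to the coboundaries. Our uniform estimate then produces a nonzero class in $H^1(\Gamma,\End V)$. Since $\omega(g)$ has rank at most two, the value of~$p$ plays no role.

Section~\ref{sec: cocycles} contains the uniform estimate. We prove the first two parts of Theorem~\ref{ithm: trichotomy} in Section~\ref{sec: gap} and the third in Section~\ref{sec: large}. The applications are in Section~\ref{sec: applications}.

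\subsection{Notation and conventions}
Throughout, $1\le p<\infty$ is fixed and $\Gamma$ is a group with a finite non-empty generating set~$S$. We write $F$ for the free group on~$S$, $K$ for the kernel of $F\to\Gamma$, and $|\cdot|$ for word length. Finite groups count as virtually cyclic. Unless we say otherwise, representations are unitary and finite-dimensional.

We use freely the inequalities
\[\|T\|_{\op}\le\|T\|_p\le\|T\|_1,\qquad\|TT'\|_p\le\|T\|_p\|T'\|_{\op},\qquad|\langle T,T'\rangle|\le\|T\|_{\op}\|T'\|_1,\]
where $\langle T,T'\rangle=\tr(TT'^*)$. If $(\rho,V)$ is a representation, then $\Gamma$ acts on $\End V$ by $g\cdot T=\rho(g)T\rho(g)^{-1}$.

For a $\Gamma$-module~$M$, let $Z^1(F,M)$ be the space of maps $a:F\to M$ satisfying $a(gh)=a(g)+g\cdot a(h)$. Restriction to~$S$ identifies it with~$M^S$, and $Z^1(\Gamma,M)$ is the subspace of maps vanishing on~$K$. If $M=\End V$ and $X\subset F$ is finite, we put $\|a\|_X=\max_{x\in X}\|a(x)\|_p$.

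The Laplacian is $\Delta=\sum_{s\in S}(2-s-s^{-1})$, so that $\langle\Delta f,f\rangle=\sum_{s\in S}\|sf-f\|^2$. A family of representations has a \emph{uniform spectral gap} if there is $\kappa>0$ such that $\Delta\ge\kappa$ on each of them.

\section{Cocycles of stable groups}\label{sec: cocycles}
In this section we assume that $\Gamma$ is $p$-stable.

\subsection{Reduction to finitely many relations}
Stability will be used only through the following lemma.

\begin{lem}\label{lem: R delta}
There are a finite non-empty set $R\subset K$ and a number $\delta>0$ with the following property. If $\varphi:F\to\Un(d)$ is a homomorphism with $\|\varphi(r)-1\|_p\le\delta$ for all $r\in R$, then there is a representation $\sigma:\Gamma\to\Un(d)$ with $\|\sigma(s)-\varphi(s)\|_p\le1$ for all $s\in S$.
\end{lem}
\begin{proof}
Exhaust $K$ by an increasing sequence of finite non-empty sets~$R_n$. If the lemma fails, there is a counterexample $\varphi_n$ for each pair $(R_n,1/n)$. Composing the $\varphi_n$ with a set-theoretic section of $F\to\Gamma$ gives an asymptotic representation $\psi_n$ with $\|\psi_n(s)-\varphi_n(s)\|_p\to0$ for $s\in S$. This contradicts stability.
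\end{proof}

We fix such $R$ and $\delta$, and write $\Gamma_R=\langle S\mid R\rangle$.

\begin{lem}\label{lem: same reps}
Every representation of $\Gamma_R$ factors through~$\Gamma$. In particular, the kernel of $\Gamma_R\to\Gamma$ lies in every finite index subgroup of~$\Gamma_R$.
\end{lem}
\begin{proof}
Let $\varphi$ be a representation of $\Gamma_R$ and let $w\in K$. Lemma~\ref{lem: R delta} applied to $\varphi^{\oplus k}$ gives $k^{1/p}\|\varphi(w)-1\|_p\le|w|$ for all~$k$, so $\varphi(w)=1$. For the second statement, take $\varphi$ to be a permutation representation.
\end{proof}

\subsection{A uniform estimate for the linearised relations}
Put $C=2/\delta$.

\begin{prop}\label{prop: uniform}
Let $(\rho,V)$ be a representation of~$\Gamma$, and let $a\in Z^1(F,\End V)$. Then there is $z\in Z^1(\Gamma,\End V)$ such that
\[\|a-z\|_S\le C\|a\|_R.\]
\end{prop}
\begin{proof}
Write $a=a_1+ia_2$, where $a_1,a_2\in Z^1(F,\End V)$ take skew-Hermitian values. Then $\|a_j\|_R\le\|a\|_R$, so it is enough to treat skew-Hermitian~$a$, with the constant~$1/\delta$. Since $Z^1(\Gamma,\End V)$ is a finite-dimensional vector space, rescaling reduces us to the following claim: if $\|a\|_R<\delta$, then there is $z\in Z^1(\Gamma,\End V)$ with $\|a-z\|_S\le1$.

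Let $k$ be a positive integer and put $\eta=k^{-1/p}$. All limits below are taken as $k\to\infty$, with $\rho$ and $a$ fixed. We also write $\rho$ for the representation $\rho\otimes1$ on $V\otimes\C^k$. Define a homomorphism $\varphi:F\to\Un(V\otimes\C^k)$ by
\[\varphi(s)=e^{\eta a(s)}\rho(s)\otimes1\qquad(s\in S).\]
For $r\in R$ we have $\varphi(r)=(1+\eta a(r)+O(\eta^2))\otimes1$. As $\|T\otimes1\|_p=\eta^{-1}\|T\|_p$, it follows that $\|\varphi(r)-1\|_p\to\|a(r)\|_p<\delta$. So for large~$k$, Lemma~\ref{lem: R delta} provides a representation $\sigma$ of $\Gamma$ on $V\otimes\C^k$ such that
\[Y_s:=\sigma(s)-\varphi(s)\quad\text{satisfies}\quad\|Y_s\|_p\le1\qquad(s\in S).\]

We now remove the directions in which the $Y_s$ are large. Each $Y_s$ has at most $\sqrt k$ singular values greater than $k^{-1/(2p)}$. Each of the corresponding right singular vectors lies in $V\otimes M'$ for some subspace $M'\subset\C^k$ of dimension at most $\dim V$. Let $M$ be the orthogonal complement of the sum of all these subspaces, let $m=\dim M$, and let $P$ be the orthogonal projection onto $V\otimes M$. Then $P$ commutes with~$\rho$, and
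\[m\ge k-|S|\sqrt k\,\dim V,\qquad\|Y_sP\|_{\op}\le k^{-1/(2p)}.\]
In particular $m/k\to1$.

Choose an orthonormal basis of~$M$. For $T\in\End(V\otimes\C^k)$, let $T_1,\dots,T_m\in\End V$ be the corresponding diagonal blocks of~$T$, and set
\[E(T)=\frac1{\eta m}\sum_{j=1}^mT_j.\]
The map $E$ is linear and equivariant for conjugation by~$\rho$, and $E(T)=E(TP)$. Passing to the block diagonal part of a matrix does not increase its Schatten norms, so $\sum_j\|T_j\|_p^p\le\|T\|_p^p$. By convexity,
\begin{equation}\label{eqn: E}
\|E(T)\|_p\le(k/m)^{1/p}\|T\|_p.
\end{equation}

For $g\in\Gamma$ put $X(g)=\sigma(g)\rho(g)^{-1}-1$. For $s\in S$ we have
\begin{equation}\label{eqn: Xs}
X(s)=(e^{\eta a(s)}-1)\otimes1+Y_s\rho(s)^{-1}.
\end{equation}
Thus $\|X(s)P\|_{\op}\to0$ and $\|X(s)\|_p\le\|a\|_S+1$. Since $\sigma$ and $\rho$ are unitary representations, the latter bound gives $\|X(g)\|_p\le|g|(\|a\|_S+1)$ for every~$g$. By~\eqref{eqn: E}, we may pass to a subsequence along which $E(X(g))$ converges for every $g\in\Gamma$. Call the limit $z(g)$. Then $z(1)=0$, and \eqref{eqn: E} and~\eqref{eqn: Xs} show that $\|z(s)-a(s)\|_p\le1$ for $s\in S$.

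It remains to see that $z$ is a cocycle. For $g\in\Gamma$ and $s\in S$,
\[X(gs)-X(g)-g\cdot X(s)=X(g)\,\rho(g)X(s)\rho(g)^{-1}.\]
Multiply on the right by $P$ and apply~$E$. The resulting right hand side has norm at most
\[(k/m)^{1/p}\,\|X(g)\|_p\,\|X(s)P\|_{\op},\]
which tends to zero. Hence $z(gs)=z(g)+g\cdot z(s)$. The elements $h$ such that $z(gh)=z(g)+g\cdot z(h)$ for all $g$ form a subgroup of~$\Gamma$, and this subgroup contains~$S$. So $z\in Z^1(\Gamma,\End V)$.
\end{proof}

\subsection{Cohomology in families}

\begin{cor}\label{cor: constant}
For each~$d$, the function
\[V\mapsto\dim H^1(\Gamma,V)-\dim H^0(\Gamma,V)\]
is locally constant on $\Hom(\Gamma,\Un(d))$.
\end{cor}
\begin{proof}
Let $e$ be a unit vector in the trivial representation~$\C$. The map $v\mapsto ve^*$ embeds $V$ equivariantly and isometrically in $(\End(V\oplus\C),\|\cdot\|_p)$. It has an equivariant left inverse of norm one, which sends $T$ to the $V$-component of~$Te$. So Proposition~\ref{prop: uniform} also holds with coefficients in~$V$.

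It follows that the linear map
\[\partial_V:V^S=Z^1(F,V)\to V^R,\qquad a\mapsto(a(r))_{r\in R}\]
has kernel $Z^1(\Gamma,V)$, and that its nonzero singular values are bounded below independently of~$V$. As $\partial_V$ depends continuously on~$V$, its rank is locally constant. Finally, $\dim H^1(\Gamma,V)-\dim H^0(\Gamma,V)=\dim Z^1(\Gamma,V)-d$.
\end{proof}

\section{Spectral gaps}\label{sec: gap}

\subsection{The Wronskian of an eigenvector}
This subsection does not use stability. Let $V$ be a representation of~$\Gamma$. For $u,v\in V$ put $u\wedge v=uv^*-vu^*\in\End V$. This pairing is $\R$-bilinear, alternating and equivariant. The operator $u\wedge v$ has rank at most two, and $\|u\wedge v\|_1\le2\|u\|\|v\|$.

Let $f\in V$ be a unit vector with $\Delta f=\lambda f$, where $0<\lambda\le2$. Then $\sum_{s\in S}\|sf-f\|^2=\lambda$, and so $\|gf-f\|\le|g|\sqrt\lambda$ for all~$g$. Define
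\[\omega(g)=gf\wedge f=(gf-f)\wedge f,\]
and let $a\in Z^1(F,\End V)$ be the element with $a(s)=\omega(s)$ for $s\in S$.

\begin{lem}\label{lem: Wronskian}
With this notation:
\begin{enumerate}
\item $\|a(r)\|_p\le|r|^2\lambda$ for all $r\in K$;
\item $\sum_{s\in S}\langle s\cdot T-T,\omega(s)\rangle=0$ for all $T\in\End V$;
\item $\sum_{s\in S}\|\omega(s)\|_2^2\ge\lambda$;
\item $\|\omega(s)\|_1\le2\sqrt\lambda$ and $|\tr\omega(s)|\le\|\omega(s)\|_2$ for all $s\in S$.
\end{enumerate}
\end{lem}
\begin{proof}
Expanding the right hand side verifies the identity
\[\omega(gh)-\omega(g)-g\cdot\omega(h)=(ghf-gf)\wedge(f-gf).\]
Its two sides therefore have trace norm at most $2|g||h|\lambda$. We also have $a(s^{-1})=-s^{-1}\cdot\omega(s)=\omega(s^{-1})$. Induction on word length now gives $\|a(w)-\omega(w)\|_1\le|w|^2\lambda$ for all $w\in F$. Since $\omega$ vanishes on~$K$, this proves~(1).

The sum in (2) is the inner product of $T$ with
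\[\sum_{s\in S}\bigl(s^{-1}\cdot\omega(s)-\omega(s)\bigr)=-\sum_{s\in S}(s^{-1}f+sf)\wedge f=(\lambda-2|S|)\,f\wedge f=0.\]

For the remaining parts, fix $s\in S$ and write $f^*(sf)=x+iy$ with $x,y$ real. Then $\|sf-f\|^2=2(1-x)$, so $x\ge0$ because $\lambda\le2$. Direct calculation gives
\[\tr\omega(s)=2iy,\qquad\|\omega(s)\|_2^2=2(1-x^2)+2y^2.\]
The last expression is at least $2(1-x)$, and summing over $s$ gives~(3). It is also at least $4y^2$, as $x^2+y^2\le1$. This gives the second inequality in~(4), and the first follows from $\omega(s)=(sf-f)\wedge f$.
\end{proof}

\subsection{Groups of virtual first Betti number at most one}
If $W$ is a representation of $\Gamma$ which is trivial on a finite index normal subgroup~$\Lambda$, then inflation-restriction gives
\begin{equation}\label{eqn: infres}
H^1(\Gamma,W)\cong\bigl(H^1(\Lambda,\C)\otimes W\bigr)^{\Gamma}.
\end{equation}
If $\vb_1(\Gamma)=0$, this vanishes for every $W$ with finite image. In this case we set $N=\Gamma$.

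Suppose instead that $\vb_1(\Gamma)=1$. Restriction to a finite index subgroup is injective on real cohomology. Hence for all sufficiently small finite index normal subgroups~$\Lambda$, the space $H^1(\Lambda,\R)$ is a line on which $\Gamma$ acts through one and the same character $\varepsilon:\Gamma\to\{\pm1\}$. By~\eqref{eqn: infres}, $H^1(\Gamma,W)=0$ whenever $W$ has finite image and does not contain~$\varepsilon$. In this case we set $\Gamma_0=\ker\varepsilon$ and $N=[\Gamma_0,\Gamma_0]$.

In both cases $N$ is normal and $\Gamma/N$ is virtually cyclic.

\begin{thm}\label{thm: gap}
Suppose that $\Gamma$ is $p$-stable and that $\vb_1(\Gamma)\le1$. Then the representations $V$ of $\Gamma$ with finite image and $V^N=0$ have a uniform spectral gap.
\end{thm}
\begin{proof}
We may assume that $V$ is irreducible, of dimension $d$ say. Let $\lambda$ be the least eigenvalue of $\Delta$ on~$V$. It is positive because $V^\Gamma=0$, and we may assume that $\lambda\le2$. Choose a unit eigenvector, and define $\omega$ and $a$ as above. Let $\ell\ge1$ bound the lengths of the elements of~$R$. By Lemma~\ref{lem: Wronskian}(1) and Proposition~\ref{prop: uniform}, there is $z\in Z^1(\Gamma,\End V)$ with
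\begin{equation}\label{eqn: close}
\|\omega(s)-z(s)\|_p\le C\ell^2\lambda\qquad(s\in S).
\end{equation}

Let $L\subset\End V$ be zero if $\vb_1(\Gamma)=0$, and the $\varepsilon$-eigenspace otherwise. Let $\pi$ be the orthogonal projection onto~$L$. We claim that for $s\in S$,
\begin{equation}\label{eqn: pi}
\|\pi\omega(s)\|_1\le\|\omega(s)\|_1,\qquad\|\pi\omega(s)\|_2^2\le\tfrac23\|\omega(s)\|_2^2.
\end{equation}
If $L=0$ there is nothing to prove. Otherwise Schur's lemma shows that $L$ is spanned by a unitary operator~$U$. Then $\pi T=d^{-1}\langle T,U\rangle U$, so
\[\|\pi T\|_1=|\langle T,U\rangle|\le\|T\|_1,\qquad\|\pi T\|_2^2=d^{-1}|\langle T,U\rangle|^2.\]
This proves the first inequality. For the second there are two cases.

If $\varepsilon=1$, we can take $U=1$, and $d\ge2$ because $[\Gamma,\Gamma]$ acts nontrivially on~$V$. The inequality then follows from Lemma~\ref{lem: Wronskian}(4).

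If $\varepsilon\ne1$, then $U$ is a non-scalar operator commuting with~$\Gamma_0$, so $V|_{\Gamma_0}$ is reducible. Since $[\Gamma_0,\Gamma_0]$ acts nontrivially, this forces $d\ge3$. As $\omega(s)$ has rank at most two, we have $|\langle\omega(s),U\rangle|^2\le\|\omega(s)\|_1^2\le2\|\omega(s)\|_2^2$. This proves~\eqref{eqn: pi}.

Put $\omega'(s)=(1-\pi)\omega(s)$. The representation $L^\perp$ has $H^1(\Gamma,L^\perp)=0$ by the discussion before the theorem. So there is $T\in L^\perp$ with $(1-\pi)z(s)=s\cdot T-T$ for all~$s$, and Lemma~\ref{lem: Wronskian}(2) gives
\[\sum_{s\in S}\langle z(s),\omega'(s)\rangle=\sum_{s\in S}\langle s\cdot T-T,\omega(s)\rangle=0.\]
By \eqref{eqn: pi} and Lemma~\ref{lem: Wronskian}(3),(4), we have $\sum_s\|\omega'(s)\|_2^2\ge\lambda/3$ and $\|\omega'(s)\|_1\le4\sqrt\lambda$. Together with~\eqref{eqn: close}, these give
\[\frac\lambda3\le\sum_{s\in S}\|\omega'(s)\|_2^2=\sum_{s\in S}\langle\omega(s)-z(s),\omega'(s)\rangle\le4|S|C\ell^2\lambda^{3/2}.\]
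Thus $\lambda\ge(12|S|C\ell^2)^{-2}$, a bound which is independent of~$V$.
\end{proof}

\section{Largeness}\label{sec: large}

\subsection{Betti numbers of cyclic covers}
Given a group $\Lambda$ with a surjection $h:\Lambda\to\Z$, we write $\Lambda_m=h^{-1}(m\Z)$. The next result says that in a stable group, the Betti numbers of such subgroups obey Schreier's formula for free groups.

\begin{prop}\label{prop: Schreier}
Suppose that $\Gamma$ is $p$-stable. Let $\Lambda\subset\Gamma$ have finite index, and let $h:\Lambda\to\Z$ be a surjection. Then for all $m\ge1$,
\[b_1(\Lambda_m)-1=m\,(b_1(\Lambda)-1).\]
\end{prop}
\begin{proof}
For $\theta\in\R$ let $\chi_\theta$ be the character $e^{i\theta h}$ of~$\Lambda$. The representations $\Ind_\Lambda^\Gamma\chi_\theta$ form a continuous family. By Corollary~\ref{cor: constant} and Shapiro's lemma, the number
\[\dim H^1(\Lambda,\chi_\theta)-\dim H^0(\Lambda,\chi_\theta)\]
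is independent of~$\theta$. Its value at $\theta=0$ is $b_1(\Lambda)-1$. The result follows, because $H^i(\Lambda_m,\C)\cong\bigoplus_{j=0}^{m-1}H^i(\Lambda,\chi_{2\pi j/m})$.
\end{proof}

\subsection{Free quotients}
The following lemma is a case of Howie's criterion~\cite{How98}.

\begin{lem}\label{lem: Howie}
Let $\Lambda$ be a finitely presented group with a surjection $h:\Lambda\to\Z$. If $b_1(\Lambda_m)\to\infty$, then some $\Lambda_m$ surjects onto $\Z*\Z$.
\end{lem}
\begin{proof}
Choose a finite presentation with generators $t,x_1,\dots,x_k$, where $h(t)=1$ and $h(x_i)=0$, and put $x_{i,j}=t^jx_it^{-j}$. After conjugating the relators by powers of~$t$, we can find $n\ge1$ such that each relator $r$ is a word in the $x_{i,j}$ with $0\le j\le n$. Let $r^{(j)}$ be the word obtained by adding $j$ to every second index. By the Reidemeister--Schreier method, $\Lambda_m$ is generated by $u=t^m$ and the $x_{i,j}$ for $j\in\Z$, subject to the relations $ux_{i,j}u^{-1}=x_{i,j+m}$ and the relators $r^{(j)}$ for $0\le j<m$.

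Take $m>n$, and let $Q$ be the quotient of $\Lambda_m$ by the normal closure of the $kn$ elements $x_{i,j}$ with $0\le j<n$. The $x_{i,j}$ with $m\le j<m+n$ also die in~$Q$, so the relators $r^{(j)}$ become words in the $x_{i,j}$ with $n\le j<m$. The relations involving $u$ serve only to eliminate the $x_{i,j}$ with $j\notin[0,m)$. Hence $Q=\langle u\rangle*H$, where $\langle u\rangle$ is infinite cyclic and $H$ is generated by the $x_{i,j}$ with $n\le j<m$. Now
\[b_1(H)=b_1(Q)-1\ge b_1(\Lambda_m)-kn-1.\]
For large $m$ this is positive, so $H$ surjects onto~$\Z$, and $Q$ onto $\Z*\Z$.
\end{proof}

\begin{thm}\label{thm: large}
If $\Gamma$ is $p$-stable and $\vb_1(\Gamma)\ge2$, then $\Gamma$ is large.
\end{thm}
\begin{proof}
Choose $\Lambda\subset\Gamma$ of finite index with $b_1(\Lambda)\ge2$, and a surjection $h:\Lambda\to\Z$. The preimage $\Lambda'$ of $\Lambda$ in $\Gamma_R$ is finitely presented, and we equip it with the pullback of~$h$. Then $\Lambda'_m$ is the preimage of~$\Lambda_m$, so $b_1(\Lambda'_m)\ge b_1(\Lambda_m)>m$ by Proposition~\ref{prop: Schreier}. By Lemma~\ref{lem: Howie}, there is a surjection $\Lambda'_m\to\Z*\Z$ for some~$m$. Its target is residually finite, so by Lemma~\ref{lem: same reps} it kills the kernel of $\Gamma_R\to\Gamma$. It therefore factors through~$\Lambda_m$.
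\end{proof}

This completes the proof of Theorem~\ref{ithm: trichotomy}.

\begin{rem}\label{rem: sharpness}
Let $\Lambda$ be an infinite finitely presented residually finite group whose first and second cohomology vanish for all unitary representations on Hilbert spaces, such as the $p$-adic lattices considered in~\cite{DGLT20}. By the Hochschild--Serre spectral sequence, the second cohomology of $\Lambda\times\Z$ vanishes for all such coefficients too. So $\Lambda$ and $\Lambda\times\Z$ are Frobenius stable by~\cite[Thm.\ 1.2]{DGLT20}. They realise the first two cases of Theorem~\ref{ithm: trichotomy}, and non-abelian free groups realise the third.

The hypothesis $p<\infty$ cannot be dropped from Theorem~\ref{ithm: trichotomy} or Theorem~\ref{ithm: amenable}, since some planar crystallographic groups are stable in the operator norm~\cite{ESS20}.
\end{rem}

\section{Amenable groups and fundamental groups}\label{sec: applications}

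\subsection{Virtually cyclic groups}
The following lemma is well known. We give a proof in order to cover all values of~$p$.

\begin{lem}\label{lem: virtually cyclic}
Virtually cyclic groups are $p$-stable.
\end{lem}
\begin{proof}
We suppress the index~$n$, and write $T\approx T'$ if $\|T-T'\|_p\to0$. Note that if $W$ is an isometry and $T\approx W$, then $T^*T\approx1$. So $T|T|^{-1}$ is eventually defined, and is an isometry with $T|T|^{-1}\approx W$.

First let $\varphi$ be an asymptotic representation of a finite group~$A$ on spaces~$V$. Let $\sigma$ be the left regular representation on $\ell^2(A,V)$, and define an isometry $W:V\to\ell^2(A,V)$ by $(Wv)(g)=|A|^{-1/2}\varphi(g)^{-1}v$. Then $\sigma(g)W\approx W\varphi(g)$ for all~$g$. Hence the average $B$ of the $\sigma$-conjugates of $WW^*$ satisfies $B\approx WW^*$, and so $B^2\approx B$. The spectral projection $P$ of $B$ for the interval $[\frac12,1]$ commutes with~$\sigma$. As $|P-B|\le2(B-B^2)$, we have $P\approx WW^*$. The polar part $W'$ of $PW$ is thus eventually an isometry onto the image of~$P$, with $W'\approx W$. So $W'^*\sigma W'$ is a representation approximating~$\varphi$.

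Next, if $\rho\approx\rho'$ are representations of~$A$, then the polar part of $|A|^{-1}\sum_g\rho'(g)\rho(g)^{-1}$ is eventually a unitary $U\approx1$ with $U\rho U^{-1}=\rho'$.

An infinite virtually cyclic group has the form $A\rtimes\langle t\rangle$ or $A_1*_AA_2$, with $A,A_1,A_2$ finite. In the first case, approximate $\varphi|_A$ by a representation~$\rho$. Choose $U\approx1$ conjugating $g\mapsto\varphi(t)\rho(g)\varphi(t)^{-1}$ to $g\mapsto\rho(tgt^{-1})$, and set $\rho(t)=U\varphi(t)$. In the second case, approximate $\varphi$ by representations on $A_1$ and on~$A_2$, and conjugate one of them by some $U\approx1$ so that they agree on~$A$. In either case we obtain a representation which approximates $\varphi$ on generators, and hence on every element.
\end{proof}

\subsection{Amenable groups}

\begin{prop}\label{prop: quotients}
Suppose that $\Gamma$ is $p$-stable and not large. Then every residually finite amenable quotient $Q$ of $\Gamma$ is virtually cyclic.
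\end{prop}
\begin{proof}
By Theorem~\ref{thm: large} we have $\vb_1(\Gamma)\le1$. Let $N$ be as in Theorem~\ref{thm: gap}, and let $\kappa$ be the spectral gap given there. Suppose that $Q$ is not virtually cyclic. As $\Gamma/N$ is virtually cyclic, the image of $N$ in $Q$ is infinite.

By amenability, there is a unit vector $f\in\ell^2(Q)$ with finite support~$D$ and $\sum_s\|sf-f\|^2<\kappa/2$. By residual finiteness, there is a finite quotient $\overline Q$ of $Q$ into which $D\cup SD$ injects, and in which the image $\overline N$ of $N$ has order at least~$2|D|$. Regard $f$ as a unit vector in $\ell^2(\overline Q)$. It still satisfies $\langle\Delta f,f\rangle<\kappa/2$.

Write $f=f_0+f_1$, where $f_0$ is $N$-invariant and $f_1$ is orthogonal to the $N$-invariants. The Cauchy--Schwarz inequality on each coset of $\overline N$ gives $\|f_0\|^2\le|D|/|\overline N|\le\frac12$. Since $N$ is normal, the $N$-invariants and their orthogonal complement are $\Gamma$-stable. Theorem~\ref{thm: gap} now yields
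\[\langle\Delta f,f\rangle\ge\langle\Delta f_1,f_1\rangle\ge\kappa\|f_1\|^2\ge\kappa/2,\]
a contradiction.
\end{proof}

\begin{thm}\label{thm: amenable}
A finitely generated amenable group $\Gamma$ is $p$-stable if and only if $\Gamma/N_p(\Gamma)$ is virtually cyclic. In particular, if $\Gamma$ is also residually finite, then it is $p$-stable if and only if it is virtually cyclic.
\end{thm}
\begin{proof}
Let $J$ be the intersection of the finite index subgroups of~$\Gamma$. Considering constant sequences of permutation representations shows that $N_p(\Gamma)\subset J$, so the second statement follows from the first.

Suppose that $\Gamma$ is $p$-stable. Finitely generated linear groups are residually finite by Mal'cev's theorem, so every representation of $\Gamma$ kills~$J$. Stability then gives $J\subset N_p(\Gamma)$. Thus $\Gamma/N_p(\Gamma)=\Gamma/J$ is residually finite. An amenable group is not large, so this quotient is virtually cyclic by Proposition~\ref{prop: quotients}.

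Conversely, suppose that $\Gamma/N_p(\Gamma)$ is virtually cyclic, and let $\varphi_n$ be an asymptotic representation of~$\Gamma$. If $g$ and $g'$ have the same image in this quotient, then $\|\varphi_n(g)-\varphi_n(g')\|_p\to0$. Composing the $\varphi_n$ with a set-theoretic section therefore gives an asymptotic representation of the quotient. By Lemma~\ref{lem: virtually cyclic} it is approximated by representations, and their pullbacks to $\Gamma$ approximate the~$\varphi_n$.
\end{proof}

\begin{cor}\label{cor: solvable}
A finitely generated virtually solvable group $\Gamma$ is $p$-stable if and only if it is virtually cyclic.
\end{cor}
\begin{proof}
One direction is Lemma~\ref{lem: virtually cyclic}. Suppose that $\Gamma$ is not virtually cyclic. Let $\Lambda$ be a solvable normal subgroup of finite index, with derived series $\Lambda=\Lambda^{(0)}\supset\Lambda^{(1)}\supset\cdots$. Choose $i\ge0$ minimal such that $Q=\Gamma/\Lambda^{(i+1)}$ is not virtually cyclic. Then $\Gamma/\Lambda^{(i)}$ is virtually cyclic, so $Q$ has a metabelian subgroup of finite index. Finitely generated metabelian groups are residually finite~\cite{Hal59}, so $Q$ is residually finite. As $Q$ is amenable and $\Gamma$ is not large, Proposition~\ref{prop: quotients} shows that $\Gamma$ is not $p$-stable.
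\end{proof}

\subsection{Hyperbolic three-manifolds and K\"ahler manifolds}

\begin{cor}\label{cor: Kleinian}
Suppose that some finite index subgroup $\Lambda\subset\Gamma$ has $b_1(\Lambda)\ge2$ and surjects onto $\Z$ with finitely generated kernel. Then $\Gamma$ is not $p$-stable. In particular, no lattice in $\PSL_2(\C)$ is $p$-stable.
\end{cor}
\begin{proof}
If the kernel is generated by $k$ elements, then $b_1(\Lambda_m)\le k+1$ for all~$m$. This is incompatible with Proposition~\ref{prop: Schreier}.

By the theorems of Agol~\cite{Ago13} and Wise~\cite{Wis21}, a hyperbolic three-manifold of finite volume has a finite cover which fibres over the circle, and has finite covers with arbitrarily large first Betti number. Both properties persist in further finite covers. Since a lattice in $\PSL_2(\C)$ is finitely generated and virtually torsion-free, it satisfies the hypothesis of the first statement.
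\end{proof}

\begin{cor}\label{cor: Kahler}
If $\Gamma$ is the fundamental group of a compact K\"ahler manifold and is $p$-stable, then $\Gamma$ has property~$(\tau)$.
\end{cor}
\begin{proof}
By Hodge theory, every finite index subgroup $\Lambda\subset\Gamma$ has even first Betti number. If some $\Lambda$ surjected onto~$\Z$, then Proposition~\ref{prop: Schreier} would give $b_1(\Lambda_2)=2b_1(\Lambda)-1$, which is odd. So $\vb_1(\Gamma)=0$, and Theorem~\ref{thm: gap} applies.
\end{proof}

\end{document}
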